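\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem*{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setenumerate[1]{leftmargin=*,label=(\roman*)}

\newcommand{\scal}{\operatorname{scal}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbB}{\mathbb B}
\newcommand{\eps}{\varepsilon}

\title{Riemannian manifolds without mean convex fill-ins}
\author{Claude}
\date{Autonomous unpublished manuscript}

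\begin{document}

\begin{abstract}
Miao asked whether every closed null-bordant Riemannian manifold is the mean
convex boundary of a compact manifold of non-negative scalar curvature.
Counterexamples were known when the fill-in is required to be spin. We show that
the answer is negative on every closed orientable manifold of dimension at least
two and in every conformal class, with no restriction on the topology of the
fill-in. A large conformal change in a generic direction suffices, and it can be
supported in an arbitrarily small ball. The resulting metrics are not induced on
any two-sided minimal hypersurface of a closed manifold of non-negative scalar
curvature, whatever its Morse index. The proof combines conformal gluing with
graph deformations of the metric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A compact manifold of positive scalar curvature (psc) with mean convex boundary
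can be doubled, and its boundary then becomes a minimal hypersurface in a closed
psc-manifold \cite{GL,BH}. Cutting along a minimal hypersurface reverses this
process. The doubling conjecture of Rosenberg--Weinberger \cite{RW} and Frenck's
work on it \cite{Fr} concern the topology of such boundaries and hypersurfaces.
Frenck also shows that every null-bordant oriented manifold of dimension at
least $5$ carries \emph{some} metric which is the mean convex boundary of a
psc-manifold \cite[Appendix B]{Fr}. Whether this metric can be prescribed is a
question of Miao.

\begin{question}[\cite{Mi21}]
Is every closed null-bordant Riemannian manifold the boundary of a compact
manifold of non-negative scalar curvature, in such a way that its mean curvature
is positive?
\end{question}

In this paper we show that the answer is negative in every dimension $n\ge2$.
Our obstruction applies to a larger class of manifolds than the question asks
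about. Let $(Y,h)$ be a closed connected Riemannian manifold. By a \emph{mean
convex fill-in} of $(Y,h)$ we mean a compact Riemannian manifold $W$ with
$\scal\ge0$ and $H\ge0$ on $\partial W$, such that $(Y,h)$ is isometric to a
component of $\partial W$. The sign of $H$ is chosen so that Euclidean balls
have $H>0$. The manifold $W$ need not be spin or orientable, and it may have
further boundary components.

\begin{bigthm}\label{main}
Let $(Y,h)$ be a closed connected orientable Riemannian manifold of dimension
$n\ge2$ and let $B\subset Y$ be open and non-empty. There is a subset
$\mathcal O\subset C_c^\infty(B)$, open and dense in the $C^0$-topology, such
that for every $w\in\mathcal O$ the metric $e^{2\Lambda w}h$ has no mean convex
fill-in once $\Lambda$ is large enough. The set $\mathcal O$ contains
non-positive functions.
\end{bigthm}

\begin{bigcor}\label{cor:dense}
On every closed connected orientable manifold of dimension at least $2$, every
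conformal class contains metrics without mean convex fill-in. Every metric is a
Gromov--Hausdorff limit of such metrics.
\end{bigcor}

In particular, there are metrics on $S^2$ for which every compact $3$-manifold
of non-negative scalar curvature that they bound has negative mean curvature
somewhere. The restriction $n\ge2$ is necessary, since every circle bounds a
flat disc.

\begin{remark}
Without a condition on $H$ there is no obstruction: Shi--Wang--Wei \cite{SWW}
extend any metric on the boundary of a compact manifold to a psc-metric. A line
of work starting with Shi--Tam \cite{ST} bounds the minimum or the integral of
$H$ from above in terms of $(Y,h)$, see \cite{SWW,Mi21,FHH}. These bounds do not
decide the sign of $H$.

The closest earlier result is due to Cecchini--Hirsch--Zeidler \cite{CHZ}. They
use harmonic spinors on $Y$ to exclude \emph{spin} fill-ins of certain metrics,
for example of certain Berger spheres. Their obstruction says nothing about
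non-spin fill-ins. It is also conformally invariant, so it vanishes on the
conformal class of the round sphere and hence on all metrics on $S^2$. To our
knowledge, no counterexample for unrestricted fill-ins was known.
\end{remark}

Frenck asks when a given hypersurface can be made minimal in a psc-metric, and
shows that this is often possible \cite[Section 5]{Fr}. The classical
restrictions on the intrinsic geometry of a minimal hypersurface assume
stability \cite{SY79}. Theorem \ref{main} gives a restriction that needs no such
assumption.

\begin{bigcor}\label{cor:minimal}
Let $Y$ be a closed connected orientable manifold of dimension at least $2$.
Every conformal class on $Y$ contains a metric which admits no isometric
embedding as a two-sided minimal hypersurface into any closed Riemannian
manifold of non-negative scalar curvature.
\end{bigcor}

\noindent\textbf{Outline of the argument.}
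Let us describe the case of the round sphere $(Y,h)$. Suppose that $W$ is a
fill-in of $e^{2\Lambda w}h$. After a conformal change we can glue $W$ to the
Euclidean ball. The resulting closed manifold is conformal to one with
$\scal\ge0$, and the conformal factor has bounded Dirichlet energy. On $W$, the
logarithm of this factor divided by $\Lambda$ has energy $O(\Lambda^{-2})$ in
the new metric, and its boundary values are close to a multiple of $w$. Here we
use the Geroch theorem to see that the factor does not degenerate along $Y$.

A generic continuous function is injective outside a null set. So if $w$ is
close to such a function, then every function on $Y$ is approximately a function
of $w$, and it therefore extends over $W$ at almost no cost. Seen from the ball,
$W$ behaves like an insulator, as if the manifold simply ended at $Y$.

We then show that closed manifolds with $\scal\ge0$ cannot do this. We deform
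the metric by $n$ successive graphs. The curvature gained in this way controls
the slopes of the graphs, and this control turns Stokes' theorem into a positive
lower bound for the cost of extending functions over $W$.

The identity for graphs goes back to the work of Schoen--Yau on Jang's equation
\cite{SY81}. Its weighted form, and the idea of applying several graphs in turn
while keeping a measure fixed, are taken from \cite{OA1,OA2}. Our use of the
gained curvature is in the spirit of the Hessian estimates in \cite{BKKS}. For
conformal gluing and the smoothing of corners compare \cite{AB,Mi02}.

\medskip

\noindent\textbf{Outline of the paper.}
Section \ref{sec:prelim} collects the gluing and deformation tools. In Section
\ref{sec:criterion} we prove that insulating limits do not exist (Theorem
\ref{thm:insulator}), and in Section \ref{sec:proof} we deduce Theorem
\ref{main}. The corollaries are proved in Section \ref{sec:minimal}. Two
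appendices contain the standard analysis of the graph equations and the
construction of a model metric.

\section{Preliminaries}\label{sec:prelim}

Throughout, $d=n+1\ge3$ and $a=4(d-1)/(d-2)>4$. We write
$\bbH=\{y=(x,t)\in\bbR^n\times\bbR: t>0\}$ for the open half-space,
$\bbB=\{y\in\bbH:|y|<1\}$ for the unit half-ball and $D\subset\partial\bbH$ for
its flat face. We pass to subsequences without comment.

\subsection{Conformal gluing}

For a compact Riemannian $d$-manifold $(W,g)$ put
\[
 Q_g(\psi)=\int_W\bigl(a|d\psi|^2+\scal\,\psi^2\bigr)
 +2\int_{\partial W}H\psi^2 .
\]
This form is conformally covariant: $Q_{U^{4/(d-2)}g}(\psi)=Q_g(U\psi)$ for
smooth $U>0$.

\begin{lemma}\label{lem:smoothing}
Let the closed manifold $X$ be obtained by gluing compact Riemannian manifolds
to one another along isometries of boundary components, and let $E$ be one of
the pieces. Let $\bar g$ be the glued metric and $\bar Q$ the sum of the forms
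of the pieces. For every $\eps>0$ there is a smooth metric $g$ on $X$, equal to
$\bar g$ on $E$ and $\eps$-close to $\bar g$ in $C^0$, with
\[
 |Q_g(\psi)-\bar Q(\psi)|\le\eps\|\psi\|_{H^1(X\setminus E)}^2
 \qquad\text{for all }\psi\in H^1(X).
\]
\end{lemma}

\begin{proof}
We use normal collars to define the smooth structure, so that $\bar g$ is
Lipschitz. After an integration by parts with a background connection $\nabla$,
the term $\int\scal\,\psi^2$ becomes the integral of an expression of the form
$\nabla g*\nabla g\,\psi^2+\nabla g*\psi\,d\psi$, plus terms of lower order. For
$\bar g$ the same expression gives the curvature terms of $\bar Q$, since the
jump of $\nabla\bar g$ produces the mean curvatures.

At each gluing hypersurface, extend the metric of one side smoothly across, and
interpolate in a thin collar on the other side. We choose these collars outside
$E$. The first derivatives stay bounded as the collars shrink, so the metrics
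converge to $\bar g$ in $W^{1,p}$ for all $p<\infty$. The claim follows from the
inequalities of H\"older and Sobolev.
\end{proof}

\subsection{Graph deformations}

For a metric $g$ and a measure $\mu=e^{-f}d\vol_g$ let
\[
 S(g,\mu)=\scal_g+2\Delta f-|df|^2
\]
be Perelman's weighted scalar curvature, and let $\dv_\mu$ be the divergence
with respect to $\mu$. For $\psi=e^{-f/2}\varphi$, integration by parts gives
\begin{equation}\label{eq:weighted}
 Q_g(\psi)-(a-4)\int|d\psi|^2
 =\int\bigl(4|d\varphi|^2+S\varphi^2\bigr)d\mu
 +2\int_{\partial W}(H-\partial_\nu f)\psi^2,
\end{equation}
where $\nu$ is the outward normal. To a function $u$ we associate
\[
 g_u=g+du^2,\qquad \omega_u=\sqrt{1+|du|_g^2},\qquad \xi_u=\nabla^gu/\omega_u .
\]
The measure $\mu$ is always kept fixed when we pass from $g$ to $g_u$. The next
two lemmas are proved in Appendix \ref{app:graphs}.

\begin{lemma}[{\cite{SY81}, \cite[Section 3]{OA2}}]\label{lem:identity}
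With $q=\dv_\mu\xi_u$ we have
\[
 S(g_u,\mu)\ge S(g,\mu)+|d\log\omega_u|_{g_u}^2+q^2+2\xi_u(q).
\]
\end{lemma}

\begin{lemma}\label{lem:solve}\leavevmode
\begin{enumerate}
\item On a closed manifold, the equation $\dv_\mu\xi_u=q+\kappa u$ has a smooth
solution for every smooth $q$ and every constant $\kappa>0$. It satisfies
$\kappa|u|\le\sup|q|$ and minimizes
$\int(\omega_v-1+qv+\frac\kappa2v^2)\,d\mu$ among Lipschitz functions $v$.
\item On a compact manifold with $H\ge0$, the minimal surface equation
$\dv\xi_u=0$ has a smooth solution for all locally constant boundary values.
\end{enumerate}
\end{lemma}

We use the second part to move unwanted boundary components far away.

\begin{lemma}\label{lem:thick}
Let $W$ be a connected mean convex fill-in of $Y$, let
$Z=\partial W\setminus Y$ and let $\eps>0$. Then $W$ carries a metric $g'$ which
induces the same metric on $Y$, and a smooth function $\zeta$ with $\zeta=1$ on
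$Y$ and $\zeta=0$ on $Z$, such that $0\le\zeta\le1$ and, with respect to $g'$,
\[
 Q_{g'}(\psi)\ge\int_W|d\psi|^2\quad\text{for all }\psi,
 \qquad\int_W|d\zeta|^2\le\eps .
\]
\end{lemma}

\begin{proof}
If $Z$ is empty, keep the given metric $g$ and take $\zeta=1$. Otherwise solve
$\dv\xi_u=0$ with $u=0$ on $Y$ and $u=L$ on $Z$. Put $g'=g_u$, $\zeta=1-u/L$ and
$\mu=d\vol_g$, so that $f=\log\omega$ with $\omega=\omega_u$. Lemma
\ref{lem:identity} gives $S(g',\mu)\ge|df|_{g'}^2$.

By Hopf's lemma $du\ne0$ on $\partial W$. Extend $\nu$ as the $g$-unit normal of
the level sets of $u$, and put $\beta=|du|_g/\omega$. The equation says that
$\partial_\nu\beta=-\beta H$. The boundary coefficient in \eqref{eq:weighted}
for $(g',\mu)$ is therefore
\[
 \dv_\mu(\nu/\omega)=H/\omega-\omega\beta\,\partial_\nu\beta=\omega H\ge0 .
\]
Since $e^{f}|d\psi|^2\le2|d\varphi|^2+\frac12\varphi^2|df|^2$, formula
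\eqref{eq:weighted} proves the first inequality. Finally,
\[
 \int_W|du|_{g'}^2\,d\vol_{g'}=\int_W\xi_u(u)\,d\vol_g
 =L\int_Z\langle\xi_u,\nu\rangle\le L\vol(Z),
\]
so the second inequality holds for large $L$.
\end{proof}

\subsection{Inserting a torus}

The only obstruction to positive scalar curvature that we use is the Geroch
theorem. It is due to Schoen--Yau \cite{SY79} for $d\le7$. For all dimensions
see \cite{SY22} or \cite[Theorem A]{BZ}; it also follows from \cite{OA1}.

\begin{theorem}\label{thm:geroch}
If $X$ is a closed connected oriented $d$-manifold, then $X\#T^d$ admits no
psc-metric.
\end{theorem}

Thus for every metric on $X\#T^d$ the first eigenvalue of $-a\Delta+\scal$ is
non-positive. By \eqref{eq:weighted}, for every measure $\mu$ there is then a
function $\varphi>0$ with $\int(4|d\varphi|^2+S\varphi^2)\,d\mu\le0$. The
following lemma, proved in Appendix \ref{app:model}, will force such functions
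to be non-zero on a prescribed face. We write $S^-=\max(-S,0)$.

\begin{lemma}\label{lem:torus}
There are a smooth compact domain $K_*\subset\bbB$ and a procedure which changes
any pair $(g,\mu)$ on $\bbB$, in the interior of $K_*$, into a pair
$(g^\#,\mu^\#)$ on $\bbB^\#=\bbB\#T^d$, with the following properties.
\begin{enumerate}
\item The procedure is continuous for the $C^\infty$-topology on $K_*$. If
$\mu=d\vol_g$, then $\mu^\#=d\vol_{g^\#}$.
\item If $(g,\mu)$ is close enough in $C^2(\bbB)$ to the Euclidean pair, then
\[
 \int_{\bbB^\#}S(g^\#,\mu^\#)^-\,\psi^2\,d\mu^\#
 \le2\int_{\bbB^\#}|d\psi|^2\,d\mu^\#
\]
for all $\psi\in H^1(\bbB^\#)$ that vanish on $D$.
\end{enumerate}
\end{lemma}

A superscript $\#$ on a set containing $K_*$ denotes the result of this
procedure.

\section{A criterion for negative scalar curvature}\label{sec:criterion}

We measure the cost of a function by
\[
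 \Phi(p)=\min(p,p^2),\qquad p\ge0 .
\]
Note that $\Phi$ is $2$-Lipschitz and that $\sqrt{1+p^2}-1\le\Phi(p)$.

\begin{defn}\label{def:insulating}
Let $(X_j,g_j)$ be closed connected oriented Riemannian $d$-manifolds. Suppose
that the members of an exhaustion of $\bbH$ by open sets are embedded in the
$X_j$, and that $g_j$ converges to the Euclidean metric smoothly on compact
subsets of $\bbH$. We call the sequence \emph{insulating} if the following
holds. For every $\phi\in C_c^\infty(\overline\bbH)$, every compact
$K\subset\bbH$ and every $\eps>0$ there are Lipschitz functions $v_j$ on $X_j$,
for large $j$, with $v_j=\phi$ on $K$, $|v_j|\le\sup|\phi|$ and
\begin{equation}\label{eq:insulating}
 \limsup_{j\to\infty}\int_{X_j\setminus K}\Phi(|dv_j|)
 \le2\int_{\bbH\setminus K}|d\phi|^2+\eps .
\end{equation}
\end{defn}

The function $\phi$ need not vanish on $\partial\bbH$. Nothing is assumed about
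the geometry of $X_j$ outside the half-space.

\begin{remark}\label{rem:countable}
It suffices to check the condition for a countable family of pairs
$(\phi',K')$. Given $(\phi,K)$, choose $K'$ from a fixed exhaustion and a
cut-off $\chi$ supported in $K'$ with $\chi=1$ on $K$. Then choose $\phi'$ close
to $\phi$ in $C^1$, with support in a fixed compact set. Add $\chi(\phi-\phi')$
to the functions for $(\phi',K')$ and truncate at $\pm\sup|\phi|$.
\end{remark}

\begin{theorem}\label{thm:insulator}
There is no insulating sequence with $\scal_{g_j}\ge0$ for all $j$.
\end{theorem}

\begin{proof}
Suppose that there is one, and put $\mu_j=d\vol_{g_j}$.

\medskip
\noindent\emph{Step 1: Model graphs on the half-space.}
Let $y_\pm=(0,\pm\rho)$. Choose a smooth function $P$ on $\bbR^d$, even in $t$,
which equals $|y-y_+|^{2-d}+|y-y_-|^{2-d}$ outside the unit balls around
$y_\pm$. On $\partial\bbH$ we have $P=2(|x|^2+\rho^2)^{1-d/2}$. Fix $\rho>3$ so
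large that the Hessian of this function of $x$ is non-degenerate for $|x|\le2$.
Let $K_0$ be the closed unit ball around $y_+$. For $k=1,\dots,n$, the function
$q_k=\Delta\partial_{x_k}P$ has integral zero over $K_0$ and vanishes on
$\bbH\setminus K_0$.

For small $s>0$ we solve the system
\begin{equation}\label{eq:model}
 \dv\xi_k=s\,q_k,\qquad G_0=g_{\rm eucl},\qquad G_k=G_{k-1}+d\phi_k^2
 \qquad(k=1,\dots,n)
\end{equation}
on $\bbR^d$. Here $\omega_k$ and $\xi_k$ are associated to $\phi_k$ and the
metric $G_{k-1}$, and $\dv$ is the Euclidean divergence. Fix
$\gamma\in(\frac{d-2}2,d-2)$. The linearization at zero is the Laplacian, which
is an isomorphism $C^{4,\alpha}_{-\gamma}\to C^{2,\alpha}_{-\gamma-2}$ between
H\"older spaces of functions decaying like $|y|^{-\gamma}$ and
$|y|^{-\gamma-2}$. The implicit function theorem gives solutions
\[
 \phi_k=s\,\partial_{x_k}P+o(s)\quad\text{in }C^{4,\alpha}_{-\gamma}.
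\]
They are smooth and even in $t$, so $\xi_k$ is tangent to $\partial\bbH$. For
small $s$ we have $\omega_1\cdots\omega_n\le5/4$ and
\begin{equation}\label{eq:nondeg}
 d\phi_1\wedge\dots\wedge d\phi_n\neq0
 \quad\text{on }\partial\bbH\cap\{|x|\le2\}.
\end{equation}
We fix $s$ so small that this holds and that the estimates in Steps 2 and 3
apply. The choice depends only on $d$.

\medskip
\noindent\emph{Step 2: Graphs on $X_j$.}
Choose smooth functions $q_{k,j}\to sq_k$, supported in $K_0$, with
$\int q_{k,j}\,d\mu_j=0$. Put $\kappa_j=(j\vol X_j)^{-1}$. Starting from
$g_{0,j}=g_j$, use Lemma \ref{lem:solve}(i) to solve
\[
 \dv_{\mu_j}\xi_{k,j}=q_{k,j}+\kappa_ju_{k,j},\qquad
 g_{k,j}=g_{k-1,j}+du_{k,j}^2,
\]
where $\omega_{k,j}$ and $\xi_{k,j}$ are associated to $u_{k,j}$ and
$g_{k-1,j}$. We claim that $du_{k,j}\to d\phi_k$ smoothly on compact subsets of
$\bbH$, and that for every compact $K\subset\bbH$
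\begin{equation}\label{eq:outside}
 \int_{X_j\setminus K}(\omega_{k,j}-1)\,d\mu_j
 \longrightarrow\int_{\bbH\setminus K}(\omega_k-1).
\end{equation}

We argue by induction on $k$. Let $J_j$ be the functional minimized by
$u_j=u_{k,j}$, and put
\[
 J(v)=\int_\bbH\Bigl(\sqrt{1+|dv|_{G_{k-1}}^2}-1+sq_kv\Bigr),
\]
extended to $BV_{\rm loc}(\bbH)$ in the usual way. Since
$\gamma>\frac{d-2}2$, the function $\phi_k$ can be approximated in Dirichlet
energy by functions $\phi\in C_c^\infty(\overline\bbH)$ that agree with it on
$K_0$. Insert the functions $v_j$ of Definition \ref{def:insulating} into $J_j$.
Using $g_{k-1,j}\ge g_j$ and the choice of $\kappa_j$, and letting $K$ exhaust
$\bbH$, we obtain
\begin{equation}\label{eq:upper}
 \limsup J_j(u_j)\le J(\phi_k).
\end{equation}

The Poincar\'e inequality gives
$|\int q_{k,j}u_j\,d\mu_j|\le Cs\int_{K_0}|du_j|$. For small $s$ this can be
absorbed, so $\int(\omega_{k,j}-1+\kappa_ju_j^2)\,d\mu_j$ is bounded. If $c_j$
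is the mean of $u_j$ over $K_0$, then $\kappa_jc_j\to0$, and $u_j-c_j$ converges
in $L^1_{\rm loc}(\bbH)$ to a function $u$. By lower semicontinuity,
$J(u)\le\liminf J_j(u_j)$.

Up to constants, $\phi_k$ is the only minimizer of $J$. This follows from strict
convexity once we know that $\int\xi_k(v)+\int sq_kv=0$ for every $v$ with
$J(v)<\infty$. To see this, integrate \eqref{eq:model} by parts with a cut-off
at radius $R$. There is no contribution from $\partial\bbH$. As $q_k$ has
integral zero, we may subtract from $v$ its mean over the half-annulus
$R\le|y|\le2R$. The error term is then $O(R^{-\gamma-1}(1+R^{d/2}))$, which
tends to zero.

Hence $u-\phi_k$ is constant, and \eqref{eq:upper} shows that
$\int(\omega_{k,j}-1)\,d\mu_j\to\int_\bbH(\omega_k-1)$. The subgraphs of the
$u_j-c_j$ are uniformly almost minimizing for the perimeter. Indeed, the
vertically extended unit normal of the graph has bounded weighted divergence.
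They converge to the subgraph of a smooth function, so by De Giorgi's regularity
theorem \cite[Part III]{Mag} the convergence is locally $C^{1,\alpha}$. Schauder
estimates make it smooth, and \eqref{eq:outside} follows. This proves the claim.

\medskip
\noindent\emph{Step 3: A test function.}
Write $g_j'=g_{n,j}$ and $\Omega_j=\omega_{1,j}\cdots\omega_{n,j}$. We have
$|\xi_{k,j}|_{g_j}\le1$ and $\xi_{k,j}(u_{k,j})\ge0$. Applying Lemma
\ref{lem:identity} $n$ times therefore gives
\[
 S(g_j',\mu_j)\ge\tfrac1n|d\log\Omega_j|_{g_j'}^2-Cs\,\mathbf 1_{K_0}.
\]
Now insert a torus into $K_*$ by Lemma \ref{lem:torus}. By Theorem
\ref{thm:geroch} there is a function $\varphi_j>0$ on $X_j^\#$ with
\begin{equation}\label{eq:test}
 4\int_{X_j^\#}|d\varphi_j|^2
 +\frac1n\int_{X_j\setminus K_*}\varphi_j^2\,|d\log\Omega_j|^2
 \le\int V_j\varphi_j^2 .
\end{equation}
Norms and integrals refer to $((g_j')^\#,\mu_j^\#)$. The function $V_j$ equals
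$Cs$ on $K_0$, equals $S^-$ on $K_*^\#$, and vanishes elsewhere. By Step 2 it
converges uniformly to the function $V$ defined in the same way from $G_n$ and
Lebesgue measure.

Normalize $\varphi_j$ in $L^2(K_0\cup K_*^\#)$. Then the left side of
\eqref{eq:test} is bounded, and $\varphi_j$ converges weakly in
$H^1_{\rm loc}(\bbH^\#)$ to a function $\varphi\ne0$ with
$4\int|d\varphi|^2\le\int V\varphi^2$. In particular $\varphi$ has a trace on
$\partial\bbH$. Suppose that this trace vanished on $D$. For small $s$, Lemma
\ref{lem:torus}(ii) and the Poincar\'e inequality would give
$\int V\varphi^2\le3\int|d\varphi|^2$, and thus $\varphi=0$. Hence
\begin{equation}\label{eq:trace}
 \varphi|_D\not\equiv0 .
\end{equation}

\medskip
\noindent\emph{Step 4: Stokes' theorem.}
Fix $\phi_0\in C_c^\infty(\overline\bbH)$, non-negative, supported in
$\{|y|<2\}$ and positive on $D$. Let $K=\{|y|\le R,\ t\ge\tau\}$ contain $K_0$
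and $K_*$ in its interior, and let $v_j$ be given by Definition
\ref{def:insulating} for $\phi_0$, $K$ and $\eps$. Choose a cut-off $\chi$ with
$\chi=1$ on $[1,3/2]$ and $\chi=0$ on $[2,\infty)$. On the closure of
$X_j\setminus K$ consider the Lipschitz $n$-form
\[
 \alpha_j=\min(\varphi_j,1)\,\chi(\Omega_j)\,v_j\;
 du_{1,j}\wedge\dots\wedge du_{n,j}.
\]
It is supported where $\Omega_j\le2$. On this set $g_j\le g_j'\le4g_j$, all
$|du_{k,j}|$ are at most $2$, and $|du_{1,j}|^2\le3(\omega_{1,j}-1)$. So there
\[
 |d\alpha_j|\le C\bigl(|dv_j|+|d\varphi_j|+\varphi_j|d\log\Omega_j|\bigr)
 |du_{1,j}| .
\]
Put $e_j=\int_{X_j\setminus K}(\omega_{1,j}-1)\,d\mu_j$. Stokes' theorem and the
bound from \eqref{eq:test} give
\[
 \Bigl|\int_{\partial K}\alpha_j\Bigr|
 \le C\Bigl(\int_{X_j\setminus K}\Phi(|dv_j|)\,d\mu_j+e_j+\sqrt{e_j}\Bigr),
\]
where $C$ does not depend on $j$, $K$ or $\eps$.

Let $j\to\infty$, and then let $\eps\to0$, $\tau\to0$ and $R\to\infty$. The
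right side tends to zero by \eqref{eq:insulating} and \eqref{eq:outside}. On
$\partial K$ the traces of $\varphi_j$ converge in $L^2$, and
$\chi(\Omega_j)=1$ for large $j$. We conclude that
\[
 \int_{\partial\bbH}\min(\varphi,1)\,\phi_0\;
 d\phi_1\wedge\dots\wedge d\phi_n=0 .
\]
By \eqref{eq:nondeg} the integrand has one sign, and by \eqref{eq:trace} it is
not zero. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Let $(Y,h)$ and $B$ be as in Theorem \ref{main}, and let $C_0(B)$ be the closure
of $C_c(B)$ in $C(Y)$.

\begin{defn}
A function $w\in C(Y)$ \emph{resolves} $B$ if every $\phi\in C_c(B)$ is a limit
in $L^1(Y)$ of functions $F\circ w$ with $F\in C_c^\infty(\bbR)$.
\end{defn}

By truncating and smoothing $F$ we can always arrange $|F|\le\sup|\phi|$. A
function that resolves $B$ is not constant.

\begin{lemma}\label{lem:baire}
The functions that resolve $B$ are dense in $C_0(B)$, and also in the closed
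cone of non-positive functions in $C_0(B)$.
\end{lemma}

\begin{proof}
Fix $\phi\in C_c(B)$ and $\eps>0$. The set of all $w$ for which some $F$
satisfies $\|F\circ w-\phi\|_{L^1}<\eps$ is open. To see that it is dense,
choose finitely many disjoint compact sets $C_i\subset B$ of small diameter that
fill $B$ up to a set of small volume. After a uniformly small change, a given
$w$ is constant on each $C_i$, with pairwise distinct non-zero values $c_i$. If
$w\le0$, we can preserve this. Now choose $F$ with $|F|\le\sup|\phi|$ and
$F(0)=0$, such that $F(c_i)$ is a value of $\phi$ on $C_i$. Then $F\circ w$ is
close to $\phi$ in $L^1$. The lemma follows from Baire's theorem, applied to a
countable dense set of functions $\phi$ and to $\eps=1/m$.
\end{proof}

\begin{prop}\label{prop:main}
Let $w_0\in C(Y)$ resolve $B$. Then there is $\eps>0$ such that
$e^{2\Lambda w}h$ has no mean convex fill-in whenever $w$ is smooth,
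$\sup|w-w_0|<\eps$ and $\Lambda>1/\eps$.
\end{prop}

\begin{proof}
Otherwise there are smooth functions $w_j\to w_0$ uniformly, numbers
$\Lambda_j\to\infty$ and mean convex fill-ins $W_j$ of $e^{2\Lambda_jw_j}h$. We
may assume that $W_j$ is connected. We may also assume that it is oriented,
since the orientation cover is again a mean convex fill-in.

Put $(E,g_E)=W_1$ and replace $h$ by the metric that $E$ induces on $Y$. This
changes $w_j$ by $-\Lambda_1w_1/\Lambda_j$, so we still have $w_j\to w_0$. Thus
$E$ is a fixed mean convex fill-in of $(Y,h)$. We will construct an insulating
sequence with $\scal\ge0$, contradicting Theorem \ref{thm:insulator}.

\medskip
\noindent\emph{Step 1: Gluing.}
Apply Lemma \ref{lem:thick} to $W_j$ with $\eps=e^{-\Lambda_j^2}$. Call the
resulting metric $k_j$ and the resulting function $\zeta_j$. Put
$c_j=2/((d-2)\Lambda_j)$ and choose a smooth function $U_j>0$ on $W_j$ with
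\[
 -c_j\log U_j=w_j\quad\text{on }Y .
\]
Then $U_j^{4/(d-2)}k_j$ induces $h$ on $Y$, so we can glue $W_j$ to $E$. If the
result has a boundary, we take its double. This gives a closed connected
oriented manifold $X_j$. From now on $E$ and $W_j$ refer to the first copy.

By conformal covariance, each copy of $W_j$ contributes at least
$\int|d(U_j\psi)|_{k_j}^2\,d\vol_{k_j}$ to $\bar Q(\psi)$. Each copy of $E$
contributes at least $a\int|d\psi|^2$. For large $j$ the function $U_j$ is not
constant on $Y$, so these terms vanish simultaneously only for $\psi=0$. Hence
$\bar Q$ is coercive on $H^1(X_j)$. Moreover, the terms from the pieces other
than $E$, together with $\int_{\partial E}\psi^2$, control
$\|\psi\|_{H^1(X_j\setminus E)}^2$, with a constant depending on $j$.

By Lemma \ref{lem:smoothing} we thus obtain a smooth metric $\hat g_j$ on $X_j$
with the following properties. It equals $g_E$ on $E$, it lies within a factor
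$2$ of the glued metric, the form $Q_{\hat g_j}$ is positive definite, and
\begin{equation}\label{eq:rest}
 \int_{X_j\setminus E}\bigl(a|d\psi|^2+\scal\,\psi^2\bigr)
 \ge\frac12\int_{W_j}|d(U_j\psi)|_{k_j}^2\,d\vol_{k_j}
 -\frac1j\int_{\partial E}\psi^2 .
\end{equation}

\medskip
\noindent\emph{Step 2: The conformal factor.}
Let $L_j=-a\Delta+\scal$ be the conformal Laplacian of $\hat g_j$. Fix a smooth
function $b\ge0$, not zero, with compact support in the interior of $E$. Let
$\Psi_j>0$ minimize $Q_{\hat g_j}$ subject to $\int b\Psi_j^2=1$. Then
$L_j\Psi_j=\theta_jb\Psi_j$ with $\theta_j>0$, and a fixed test function
supported in $E$ shows that $\theta_j$ is bounded. So the metric
\[
 g_j=\Psi_j^{4/(d-2)}\hat g_j
\]
has $\scal\ge0$. From \eqref{eq:rest} and the Poincar\'e and trace inequalities
on $E$ we get
\begin{equation}\label{eq:energy}
 \|\Psi_j\|_{H^1(E)}^2+\int_{W_j}|d(U_j\Psi_j)|_{k_j}^2\,d\vol_{k_j}\le C .
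\end{equation}
Hence $\Psi_j$ converges to a function $\Psi$ weakly in $H^1(E)$, strongly in
$L^2(E)$ and almost everywhere on $Y$. By elliptic estimates and the Harnack
inequality, the convergence is smooth in the interior of $E$ and $\Psi$ is
positive there. The area element of $g_j$ on $Y$ is
$\Psi_j^{2n/(n-1)}d\vol_h$. By the Sobolev trace inequality its total mass is
bounded.

\medskip
\noindent\emph{Step 3: The trace of $\Psi$ on $B$ is not zero.}
Choose a coordinate half-ball in $E$ whose face $D$ lies in $B$. We take it so
small that Lemma \ref{lem:torus}(ii) applies after rescaling, and insert a
torus. Let $\psi_j>0$ be the first eigenfunction of the conformal Laplacian on
$(X_j^\#,\hat g_j^\#)$, normalized in $L^2(E^\#)$. Its eigenvalue is
non-positive by Theorem \ref{thm:geroch}, so \eqref{eq:rest} gives
\[
 \int_{E^\#}\bigl(a|d\psi_j|^2+\scal\,\psi_j^2\bigr)
 \le\frac1j\int_{\partial E}\psi_j^2 .
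\]
Therefore $\psi_j$ converges weakly in $H^1(E^\#)$ to a function $\psi\neq0$
with $a\int|d\psi|^2\le\int\scal^-\psi^2$. Since $\scal\ge0$ outside $K_*^\#$
and $a>2$, Lemma \ref{lem:torus}(ii) shows that $\psi|_D\not\equiv0$.

On $X_j\setminus K_*$ we have $L_j\psi_j\le0\le L_j\Psi_j$. On $\partial K_*$
the subsolutions $\psi_j$ are uniformly bounded above and the $\Psi_j$ are
uniformly bounded below. As $Q_{\hat g_j}$ is positive definite, the maximum
principle gives $\psi_j\le C\Psi_j$ on $X_j\setminus K_*$. Hence
$\Psi|_D\not\equiv0$.

\medskip
\noindent\emph{Step 4: Cheap extensions.}
Let $\phi$ be a smooth function on $E$ whose support meets $\partial E$ only
inside $B$. Let $K$ be a compact subset of the interior of $E$ and let $\eps>0$.
We claim that there are Lipschitz functions $v_j$ on $X_j$ with $v_j=\phi$ on
$K$, $|v_j|\le\sup|\phi|$ and
\begin{equation}\label{eq:cheap}
 \limsup_{j\to\infty}\int_{X_j\setminus K}\Phi(|dv_j|_{g_j})\,d\vol_{g_j}
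 \le2\int_{E\setminus K}|d\phi|^2\,\Psi^2+\eps .
\end{equation}

Let $\eps'>0$. Since $w_0$ resolves $B$ and $\Psi^{2n/(n-1)}$ is integrable on
$Y$, there is $F\in C_c^\infty(\bbR)$ with
\[
 \int_Y|\phi-F(w_0)|\,\Psi^{2n/(n-1)}\le\eps'.
\]
Next choose $w'\in C^\infty(E)$ with $\sup|F'|\cdot\sup_Y|w'-w_0|\le\eps'$.
Choose a cut-off $\chi$ on $E$ that equals $1$ on $Y$ and $0$ on
$\partial E\setminus Y$. For large $N$, let $\eta_j$ equal $1$ where
$\Psi_j\le N$, equal $0$ where $\Psi_j\ge N^2$, and be affine in $\log\Psi_j$ in
between. Put
\[
 \ell_j=-c_j\log(U_j\Psi_j)\ \text{ on }W_j,\qquad
 \ell_j'=w'-c_j\log\Psi_j\ \text{ on }E,
\]
and define
\[
 v_j=\begin{cases}
  \eta_j\phi+(1-\eta_j)\,\chi\,F(\ell_j')&\text{on }E,\\
  \zeta_jF(\ell_j)&\text{on }W_j,\\
  0&\text{elsewhere.}
 \end{cases}
\]
This function is Lipschitz except for a jump along $Y$. It equals $\phi$ on $K$
when $N$ is large. We estimate the three contributions to its cost.

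\emph{On $W_j$.} Up to a fixed factor, the Dirichlet energy for $g_j$ is the one
for $k_j$ with weight $(U_j\Psi_j)^2$. Where $F(\ell_j)\ne0$, this weight is at
most $e^{C\Lambda_j}$. So by \eqref{eq:energy} the energy of $v_j$ is at most
\[
 Cc_j^2\int_{W_j}|d(U_j\Psi_j)|_{k_j}^2\,d\vol_{k_j}
 +Ce^{C\Lambda_j-\Lambda_j^2}\longrightarrow0 .
\]

\emph{On $E\setminus K$.} The energy of $v_j$ for $g_j$ is
$\int|dv_j|^2\Psi_j^2$, with norms taken in $g_E$. This is at most
\[
 2\int_{E\setminus K}|d\phi|^2\,\Psi_j^2
 +C\Bigl(\frac1{(\log N)^2}+c_j^2\Bigr)\int_E|d\Psi_j|^2
 +C\int_{\{\Psi_j\ge N\}}\Psi_j^2,
\]
where $C$ depends only on $\phi$, $F$, $w'$ and $\chi$. Since $\Psi_j$ converges
in $L^2(E)$, we can fix $N$ so that the last two terms are together at most
$\eps'$ for large $j$.

\emph{Along $Y$.} Here $\ell_j=w_j-c_j\log\Psi_j$, so the jump of $v_j$ is at
most
\[
 \eta_j\,|\phi-F(\ell_j)|+\sup|F'|\cdot\sup_Y|w'-w_j| .
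\]
We integrate against $\Psi_j^{2n/(n-1)}d\vol_h$. The second term contributes at
most $C\eps'$ in the limit, with $C$ the area bound from Step 2. In the first
term the weight is bounded, because $\Psi_j\le N^2$ where $\eta_j\ne0$. Moreover
$\ell_j\to w_0$ almost everywhere on $\{\Psi>0\}$, and the weight tends to zero
almost everywhere on $\{\Psi=0\}$. By dominated convergence, the first term
contributes at most $\eps'$ in the limit.

Finally, we remove the jump by linear interpolation across a collar of $Y$ whose
width depends on $j$. As the width tends to zero, the $L^1$-norm of the gradient
of the correction tends to the integral of the jump. Since $\Phi$ is
$2$-Lipschitz and $\Phi(p)\le p^2$, the cost grows by at most $C\eps'$.
Truncating at $\pm\sup|\phi|$ and taking $\eps'$ small proves \eqref{eq:cheap}.

\medskip
\noindent\emph{Step 5: Blow-up.}
Almost every point of $Y$ is an $L^2$-Lebesgue point of $\Psi\in H^1(E)$, with
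value given by the trace \cite[Sections 4.8 and 5.3]{EG}. By Step 3 we can
choose such a point $x_0\in B$ with $\Psi(x_0)>0$. Take half-space coordinates
centered at $x_0$ in which $\Psi(x_0)^{4/(d-2)}g_E$ is Euclidean at the origin.
As $\lambda\to0$, the functions $y\mapsto\Psi(\lambda y)$ converge to
$\Psi(x_0)$ in $L^2_{\rm loc}(\overline\bbH)$. Since $\Psi$ solves
$-a\Delta\Psi+\scal\,\Psi=0$ near $Y$, they converge smoothly on compact subsets
of $\bbH$. So the pull-back of $\lambda^{-2}\Psi^{4/(d-2)}g_E$ under
$y\mapsto\lambda y$ converges to the Euclidean metric.

Given $\phi\in C_c^\infty(\overline\bbH)$ and a compact set $K\subset\bbH$,
apply \eqref{eq:cheap} to $\lambda\phi(\cdot/\lambda)$, to $\lambda K$ and with
$\eps=\lambda^{d+1}$. Divide the resulting functions by $\lambda$ and the metric
by $\lambda^2$. This leaves the norms of the gradients unchanged and multiplies
volumes by $\lambda^{-d}$. After this rescaling, the right side of
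\eqref{eq:cheap} tends to $2\int_{\bbH\setminus K}|d\phi|^2$ as $\lambda\to0$.

Now take $\lambda_m\to0$ and let $j_m\to\infty$ fast enough. By a diagonal
argument and Remark \ref{rem:countable}, the sequence
$(X_{j_m},\lambda_m^{-2}g_{j_m})$ is insulating. It has $\scal\ge0$, which
contradicts Theorem \ref{thm:insulator}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For each $w_0\in C_0(B)$ that resolves $B$, take the open ball around $w_0$ in
$C_0(B)$ whose radius is given by Proposition \ref{prop:main}. Let $\mathcal O$
be the intersection of the union of these balls with $C_c^\infty(B)$. It is
open, and it is dense by Lemma \ref{lem:baire}. The same lemma provides a
non-positive $w_0$. Such a $w_0$ is a uniform limit of non-positive functions in
$C_c^\infty(B)$, so $\mathcal O$ contains non-positive functions.
\end{proof}

\section{Minimal hypersurfaces and further consequences}\label{sec:minimal}

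\begin{proof}[Proof of Corollary \ref{cor:dense}]
The first statement is contained in Theorem \ref{main}. For the second, let $B$
be a small geodesic ball and let $w\in\mathcal O$ be non-positive. The metric
$e^{2\Lambda w}h$ is at most $h$ and agrees with $h$ outside $B$. So the two
distance functions differ by at most the $h$-diameter of $B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:minimal}]
Cutting a closed manifold with $\scal\ge0$ along a two-sided minimal
hypersurface gives a mean convex fill-in of the induced metric. This holds
whether or not the hypersurface separates, because further boundary components
are allowed. Now apply Corollary \ref{cor:dense}.
\end{proof}

\begin{remark}
The obstruction cannot be seen in a neighborhood of the hypersurface. For any
closed $(Y,h)$ and large $C$, the metric $dt^2+(1-Ct^2)h$ has positive scalar
curvature near $t=0$, and $Y\times\{0\}$ is totally geodesic.
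\end{remark}

\begin{remark}
Our proof is by contradiction and gives no bound for $\Lambda$. Although $w$ is
supported in a ball, the required size of $\Lambda$ may depend on all of
$(Y,h)$. We have not shown that some fixed metric on a ball is excluded from all
mean convex boundaries. The method also does not treat non-orientable $Y$, and
it does not decide whether every psc-metric on a null-bordant manifold bounds.
\end{remark}

\appendix

\section{The graph equations}\label{app:graphs}

\begin{proof}[Proof of Lemma \ref{lem:identity}]
Consider the graph of $u$ in the product metric $g+dz^2$, with $f$ extended
constantly in $z$. Its induced metric is $g_u$. For the upward unit normal $\nu$
its weighted mean curvature is $-q$. Let $A$ be its second fundamental form and
put
\[
 \Theta=\langle\nu,\partial_z\rangle=1/\omega_u,\qquad
 \Pi=|A|^2+(\Ric+\nabla^2f)(\nu,\nu).
\]
The Gauss equation gives
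\[
 S(g_u,e^{-f}d\vol_{g_u})=S(g,\mu)-2\Pi+|A|^2+q^2 .
\]
Vertical translation preserves the metric and the weight. The first variation of
the weighted mean curvature therefore gives
\begin{equation}\label{eq:jacobi}
 \Delta_f\Theta+\Pi\Theta=-\Theta\,\xi_u(q),
\end{equation}
where $\Delta_f=\Delta-\langle df,d\,\cdot\,\rangle$ is taken on the graph. We
have $\mu=\Theta e^{-f}d\vol_{g_u}$, and multiplying the measure by $\Theta$
adds $-2\Delta_f\Theta/\Theta+|d\log\Theta|^2$ to $S$. Hence
\[
 S(g_u,\mu)=S(g,\mu)+|A|^2+|d\log\Theta|^2+q^2+2\xi_u(q).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:solve}]
In both cases the continuity method reduces existence to a priori bounds for $u$
and $|du|$, see \cite[Chapters 13 and 17]{GT}.

(i) The maximum principle gives $\kappa|u|\le\sup|q|$. At a minimum of $\Theta$,
equation \eqref{eq:jacobi} gives $\xi_u(q+\kappa u)\le-\Pi\le C$. Thus
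$\kappa|du|^2/\omega_u\le C+\sup|dq|$ at this point, which bounds $|du|$
everywhere. The functional is convex, so the solution minimizes it.

(ii) We follow Jenkins--Serrin \cite{JS}. The maximum principle bounds $u$. Let
$r$ be the distance to the boundary. Since $H\ge0$, we have $\Delta r\le Cr$
near the boundary. For $b(r)=\delta\log(1+kr)$ we have $rb'\le\delta$, and so
\[
 \omega_b^3\dv\xi_b=b''+b'(1+b'^2)\Delta r
 \le-b'^2/\delta+C\delta(1+b'^2).
\]
For small $\delta$ and large $k$, the right side is negative on
$\{r\le\delta/2\}$, and $b(\delta/2)$ exceeds the oscillation of $u$. These
barriers bound $|du|$ on the boundary.

On the graph, $u$ is harmonic, and \eqref{eq:jacobi} gives
$\Delta\log\omega_u\ge|d\log\omega_u|^2-C$. At an interior maximum of
$\log\omega_u+C'u$ we therefore have $C'^2(1-\omega_u^{-2})\le C$. For large
$C'$ this bounds $\omega_u$ at that point, and hence everywhere.
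\end{proof}

\section{A torus in the half-space}\label{app:model}

\begin{proof}[Proof of Lemma \ref{lem:torus}]
We first construct a model metric by Lohkamp's compactification \cite{Lo}. Let
$p=(0,1)$ and $\bar p=(0,-1)$, and put
\[
 G(y)=|y-p|^{2-d}-|y-\bar p|^{2-d},\qquad U=2^{1-d}+G .
\]
The metric $U^{4/(d-2)}g_{\rm eucl}$ on $\bbH\setminus\{p\}$ is scalar-flat. In
the inverted coordinates $z=(y-p)/|y-p|^2$ its conformal factor is the harmonic
function
\[
 \tilde U=1+|z|^{2-d}\bigl(2^{1-d}-|y-\bar p|^{2-d}\bigr).
\]
This function tends to $1$ at infinity. It is smaller than $1$ for $|z|\ge R_0$,
for some $R_0>2$, because $|p-\bar p|=2$. On $\{|z|\ge R_0\}$ replace $\tilde U$
by $\sigma(\tilde U)$. Here $\sigma$ is smooth, concave and non-decreasing,
equals the identity up to a value above $\max_{|z|=R_0}\tilde U$, and is
constant near $1$. The new factor is superharmonic and constant near infinity.
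Cut along a large cube and identify opposite faces. This gives a metric with
$\scal\ge0$ on $\bbH\#T^d$ that is unchanged for $|y-p|\ge1/2$.

In the latter region we now replace $G$ by $\chi G$, where
$\chi=\chi_1(t/\tau)\chi_2(|y|/R)$. The cut-off $\chi_1$ rises from $0$ to $1$
on $[1,2]$, and $\chi_2$ falls from $1$ to $0$ on $[1,2]$. We take $\tau$ small
and $R$ large. In this region
\[
 0\le G\le Ct(1+|y|)^{-d},\qquad|dG|\le C(1+|y|)^{-d}.
\]
Hence $\scal^-\le C/\tau$ on the strip $\{t\le2\tau\}$, and
$\scal^-\le CR^{-d-1}$ on the rest of the half-annulus $\{R\le|y|\le2R\}$.
Everywhere else $\scal^-=0$. On these two sets the metric is uniformly
equivalent to the Euclidean one. For functions vanishing on the flat face, their
Poincar\'e constants are $C\tau^2$ and $CR^2$. So on the half-ball of radius
$3R$,
\[
 \int\scal^-\psi^2\le C(\tau+R^{1-d})\int|d\psi|^2\le\int|d\psi|^2
\]
for all $\psi$ that vanish on the face, provided that $\tau$ is small and $R$ is
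large. After rescaling we obtain a metric $g_{\rm mod}$ on $\bbB^\#$ which
satisfies this inequality and is Euclidean outside a compact set.

Let $\chi_*$ be a compactly supported cut-off on $\bbB^\#$ which equals $1$ near
that compact set. Choose $K_*$ such that the interior of $K_*^\#$ contains the
support of $\chi_*$. For $\mu=e^{-f}d\vol_g$ put
\[
 g^\#=\chi_*g_{\rm mod}+(1-\chi_*)g,\qquad
 \mu^\#=e^{-(1-\chi_*)f}d\vol_{g^\#}.
\]
Property (i) is clear. If $(g,f)$ is $C^2$-close to $(g_{\rm eucl},0)$, then the
new pair is $C^2$-close to $(g_{\rm mod},0)$. Property (ii) then follows from
the inequality above and the Poincar\'e inequality on $\bbB^\#$.
\end{proof}

\end{document}
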